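\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Sharp Moser-Trudinger inequalities on K\"ahler manifolds]{Sharp Moser-Trudinger inequalities on compact K\"ahler manifolds and Seshadri constants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Aubin's ``hypoth\`ese fondamentale'' with its optimal constant on every compact K\"ahler manifold, for all exponents above an explicit threshold. In dimension $n$, the best constant in the estimate of $\int e^{-ku}$ by the Monge-Amp\`ere energy of a potential $u\le0$ equals that of the unit ball if and only if $k$ times the Seshadri constant of the K\"ahler class is at least $n+1$. We also obtain the sharp inequality in Aubin's original normalization, with an additive constant independent of $k$, and the exponential inequality at the critical coefficient, which extends the theorem of Moser and Fontana to K\"ahler potentials in all dimensions. Applications are given to Fano manifolds and to Monge-Amp\`ere equations of mean field type.
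\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By Fontana's extension \cite{Fo} of the theorems of Trudinger \cite{Tr} and Moser \cite{Mo}, every closed Riemannian surface $X$ has a constant $C$ such that
\begin{equation}\label{eq:fontana}
\int_X e^{4\pi u^2/\|\nabla u\|^2}dV\le C,\qquad
\log\int_X e^{-ku}dV\le\frac{k^2}{16\pi}\|\nabla u\|^2+\log C
\end{equation}
for all $k>0$ and all $u\neq0$ of mean zero. The numbers $4\pi$ and $1/16\pi$ are optimal, and they are the same on all surfaces.

In his work on K\"ahler-Einstein metrics Aubin \cite{Au} proposed a version of \eqref{eq:fontana} for K\"ahler potentials in complex dimension $n$, with $k^{n+1}$ in place of $k^2$ and a Monge-Amp\`ere energy in place of the Dirichlet integral. Inequalities of this kind were proved by Berman and Berndtsson \cite{BB} for integral K\"ahler classes and by Di Nezza, Guedj and Lu \cite{DGL} for all K\"ahler classes. Neither work gives the best constant. Since K\"ahler potentials do not form a cone, that constant depends on $k$, and for fixed $k$ it may depend on the manifold \cite[Section 6]{BB}. We show here that both dependences disappear once $k$ reaches a threshold, and we identify the threshold and the constant.

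\subsection{Statement of the main results}

Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n$, with a smooth volume form $dV$. Put $dd^c=\frac{i}{2\pi}\partial\bar\partial$, $\omega_u=\omega+dd^cu$, $V=\int_X\omega^n$ and
\begin{gather*}
E(u)=E_\omega(u)=\frac1{n+1}\sum_{j=0}^n\int_Xu\,\omega_u^j\wedge\omega^{n-j},\\
I(u)=\int_Xu\,(\omega^n-\omega_u^n),\qquad J(u)=\int_Xu\,\omega^n-E(u).
\end{gather*}
We write $\mathcal E^1(X,\omega)$ for the space of $\omega$-psh functions with $E(u)>-\infty$. The \emph{Seshadri constant} $\eps(\omega,x)$ is the supremum of all $t>0$ for which some $\omega$-psh function is smooth on $X\setminus\{x\}$ and equals $t\log|z|^2+O(1)$ in coordinates centered at $x$. When $[\omega]=c_1(L)$ this is the usual Seshadri constant of $L$ (see \cite{CG}). The number
\[
\eps(\omega):=\inf_{x\in X}\eps(\omega,x)
\]
depends only on $[\omega]$, and satisfies $0<\eps(\omega)\le V^{1/n}$ and $\eps(k\omega)=k\eps(\omega)$.

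\subsubsection{The logarithmic inequalities}

\begin{thm}\label{thm:main}
Let $(X,\omega)$ be a compact K\"ahler manifold and fix $k_0>(n+1)/\eps(\omega)$. There is a constant $B$, depending only on $\omega$, $dV$ and $k_0$, such that
\begin{equation}\label{eq:mainE}
\log\int_Xe^{-ku}dV\le\frac{k^{n+1}}{(n+1)^n}\,(-E(u))+B
\end{equation}
for all real $k\ge k_0$ and all $u\in\mathcal E^1(X,\omega)$ with $\int_Xu\,\omega^n\le0$. If $\int_Xu\,\omega^n=0$ and $k\ge(n+1)^{1/n}k_0$, then moreover
\begin{equation}\label{eq:mainI}
\log\int_Xe^{-ku}dV\le\Big(\frac{k}{n+1}\Big)^{n+1}I(u)+B .
\end{equation}
\end{thm}

The main theorem of \cite{BB} assumes that $[\omega]$ is integral and $\sup_Xu=0$, and bounds the left side of \eqref{eq:mainE} by $Ak^{n+1}(-E(u)/n!)+B$ with $A=1+O(1/k)$. Theorem \ref{thm:main} replaces this value of $A$ by $n!/(n+1)^n$, which decays exponentially with the dimension, in every K\"ahler class. Inequality \eqref{eq:mainI} has the form that Aubin asked for. It is stronger than \eqref{eq:mainE} for functions of mean zero, because $I\le(n+1)J$.

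To describe the sharpness of the theorem, let $A(k)$ be the infimum of all $A>0$ such that
\[
\sup\Big\{\log\int_Xe^{-ku}dV+Ak^{n+1}E(u)\ :\ u\in\mathcal E^1(X,\omega),\ u\le0\Big\}<\infty .
\]

\begin{thm}\label{thm:optimal}
For every $k>0$ one has $A(k)\ge(n+1)^{-n}$, and
\[
A(k)=(n+1)^{-n}\iff k\,\eps(\omega)\ge n+1 .
\]
For each fixed $k$ in this range the coefficient in \eqref{eq:mainE} cannot be lowered, even if one requires $\sup_Xu=0$ or $\int_Xu\,\omega^n=0$. Neither can the coefficient in \eqref{eq:mainI}.
\end{thm}

The Seshadri constant can thus be read off from the Moser-Trudinger inequality. The normalization $u\le0$ matters for the first assertion, since with $\sup_Xu=0$ no energy term is needed for small $k$. We do not know whether the infimum $A(k)$ is always attained when $k\eps(\omega)=n+1$, and we do not claim that the range of $k$ in \eqref{eq:mainI} is the largest possible.

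\subsubsection{The exponential inequality}

The first inequality in \eqref{eq:fontana} also extends, with no loss in the coefficient and no condition on the class.

\begin{thm}\label{thm:moser}
On every compact K\"ahler manifold there is a constant $C$ such that
\begin{equation}\label{eq:moser}
\int_X\exp\Big(n\,\frac{|u|^{(n+1)/n}}{I(u)^{1/n}}\Big)dV\le e^{C(1+I(u))}
\end{equation}
for all nonzero $u\in\mathcal E^1(X,\omega)$ with $\int_Xu\,\omega^n=0$. If the coefficient $n$ is replaced by a larger number, the integrals are unbounded on the subset where $I(u)\le1$.
\end{thm}

For $n=1$ one has $I(u)=\|\nabla u\|^2/4\pi$, in agreement with \eqref{eq:fontana}. For $n\ge2$ the exponential growth of the right side cannot be avoided in general (Remark \ref{rem:growth}).

\subsubsection{Applications to Fano manifolds and Monge-Amp\`ere equations}

Using the boundedness of Fano manifolds, it is shown in \cite[Theorem 1.2]{BB} that in the anti-canonical class the multiplicative constant can be chosen to depend on $n$ alone. We obtain explicit values.

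\begin{cor}\label{cor:fano}
Let $X$ be Fano and $[\omega]=c_1(-K_X)$. Then Theorem \ref{thm:main} holds with any $k_0>n(n+1)^2/2$. For $0<k\le k_0$, inequality \eqref{eq:mainE} holds with the coefficient $k\,(k_0/(n+1))^n$.
\end{cor}

We also find the critical parameter for the functional
\[
\mathcal G_a(u)=\frac1k\log\int_Xe^{-ku}dV+\frac1V\int_Xu\,\omega^n-\frac{k^n}{a}J(u).
\]
In our normalization, the explicit range of existence in \cite[Section 7.1]{BB} is $a<n!$, for integral classes and large $k$.

\begin{cor}\label{cor:ma}
Suppose that $k\eps(\omega)\ge n+1$. If $0<a<(n+1)^n$, then $\mathcal G_a$ attains its maximum at a smooth K\"ahler potential, which solves
\begin{equation}\label{eq:mf}
\omega_u^n=\frac a{k^n}\,\frac{e^{-ku}dV}{\int_Xe^{-ku}dV}+\Big(1-\frac a{k^nV}\Big)\omega^n .
\end{equation}
If $a>(n+1)^n$, then $\mathcal G_a$ is unbounded above.
\end{cor}

\subsection{Relations to previous results}

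\subsubsection*{The K\"ahler setting}
The closest earlier results are those of \cite{BB} and \cite{DGL}. The constant in \cite{DGL} depends on $(X,\omega)$ through a uniform integrability exponent. See \cite{DZZ} for versions in big classes and for further references. When the inequalities of \cite{BB,DGL} are rewritten for functions of mean zero, an additive term of size $k^{n+1}$ appears. This discrepancy with Aubin's formulation is noted in \cite[Section 6]{BB}, and \eqref{eq:mainI} removes it.

Sharp results were known in special situations. Besides \eqref{eq:fontana}, there is the inequality of Ding and Tian \cite{DT} on K\"ahler-Einstein Fano manifolds, which on $\PP^n$ is \eqref{eq:mainE} at the threshold $k\eps(\omega)=n+1$. Zhang \cite{Zh} solved a different extremal problem: for an ample class, the supremum of the $k$ for which $\int e^{-k(u-E(u)/V)}dV$ is bounded is the $\delta$-invariant. To our knowledge the best constant in Aubin's inequality had not been found on a general K\"ahler manifold of dimension at least two. Theorem \ref{thm:optimal} may be viewed as an analytic counterpart of Fujita's description \cite{Fu} of Seshadri constants by volumes on a blow-up.

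\subsubsection*{The setting of domains}
The constant $(n+1)^{-n}$ was obtained in \cite{BB} for $S^1$-invariant functions on the ball. The symmetry assumption was recently removed by Chen and Ma \cite{CM} and by Deng, Wang, Wang and Zhou \cite{DWWZ}. The latter authors also prove the exponential inequality at the critical coefficient on strictly pseudoconvex domains. These results concern psh functions with zero boundary values. They cannot be transferred to $X$ by a partition of unity, which destroys plurisubharmonicity, and we do not use them. As in \cite{DWWZ}, we pass from the logarithmic to the exponential inequality through volumes of sublevel sets and Moser's one-dimensional lemma.

\subsection{Outline of the proof of Theorem \ref{thm:main}}

Berman and Berndtsson bound the Bergman kernel $K_\phi$ of an adjoint line bundle from below by convexity along geodesics, and then use that $\int K_\phi e^{-\phi}$ is the dimension of the space of sections. On the ball, they obtain the sharp lower bound at the center by starting the geodesic at a concentrated Fubini-Study potential. There, however, the space of holomorphic functions has infinite dimension, and they ask for a local bound on $\int K_\phi e^{-\phi}$ \cite[Section 3.3]{BB}.

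We follow their scheme with the Bergman kernels of coordinate balls. The first new ingredient, Proposition \ref{prop:cover}, bounds the local integral of $K_\phi e^{-\phi}$ by the Monge-Amp\`ere mass of $\log K_\phi+|z|^2$. On a compact K\"ahler manifold this mass is bounded for cohomological reasons, because local Bergman kernels can be glued as in Demailly's regularization \cite{De}. The Seshadri condition lets us place a Fubini-Study potential at any point of $X$ (compare \cite{WN}), and the convexity argument then gives the sharp lower bound everywhere. This proves the inequality for $k=k_0$.

For larger $k$ we apply it to the $\omega$-psh envelope of $ku/k_0$. Envelopes of functions of $u$ were used in this subject in \cite{DGL}. The second new ingredient, Proposition \ref{prop:envelope}, estimates their energy with no loss of constants, in terms of the Levi forms of the level sets of $u$. The integrals that occur resemble the boundary terms in Berman's Morse inequalities \cite{Be}. The same proposition leads to Theorem \ref{thm:moser}.

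\subsection{Notation and preliminaries}\label{sec:prelim}

The letter $C$ denotes constants that may change from line to line. They are independent of $u$ unless we say otherwise. The choice of $dV$ affects only such constants, so until Section \ref{sec:appl} we take $dV=\omega^n/V$. The following standard facts, valid for any K\"ahler form, can be found in \cite{BBGZ,GZ}.

\subsubsection*{Energy}
For $u,v\in\mathcal E^1(X,\omega)$ one has $E(u+c)=E(u)+cV$, $E_{k\omega}(ku)=k^{n+1}E_\omega(u)$, $0\le I\le(n+1)J$, and
\begin{equation}\label{eq:basic}
E(v)-E(u)\le\int_X(v-u)\,\omega_u^n,\qquad \sup_Xu\le\frac1V\int_Xu\,\omega^n+C .
\end{equation}
Every $u\in\mathcal E^1(X,\omega)$ is a decreasing limit of smooth K\"ahler potentials \cite{De,BK}, and $E$, $I$, $J$ converge along such sequences. We can adjust the means by constants tending to zero and apply Fatou's lemma. It therefore suffices to prove \eqref{eq:mainE}, \eqref{eq:mainI} and \eqref{eq:moser} for smooth $u$.

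\subsubsection*{Geodesics}
Two bounded $\omega$-psh functions $u_0,u_1$ are joined by a weak geodesic $(u_s)_{0\le s\le1}$ (see \cite{Bn2}). The function $(z,\xi)\mapsto u_{\operatorname{Re}\xi}(z)$ is $\omega$-psh on $X\times\{0<\operatorname{Re}\xi<1\}$. The path is convex and uniformly Lipschitz in $s$, and $E(u_s)$ is affine.

\subsubsection*{Envelopes}
For $f$ continuous on $X$, let $Pf=P_\omega f$ be the largest $\omega$-psh function below $f$. It is continuous, and $\omega_{Pf}^n$ is carried by the contact set $\{Pf=f\}$. By the differentiability theorem of Berman and Boucksom (see \cite{BBGZ} for arbitrary classes),
\begin{equation}\label{eq:diff}
\frac d{dq}E(P(f+qg))=\int_Xg\,\omega^n_{P(f+qg)}\qquad(g\in C^0(X)).
\end{equation}
If $f$ is smooth on an open set $U$, then on $U$
\begin{equation}\label{eq:contact}
\omega+dd^cf\ge0\ \text{ at contact points},\qquad \omega_{Pf}^n\le\mathbf 1_{\{Pf=f\}}(\omega+dd^cf)^n .
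\end{equation}
The first statement holds because $f$ touches $Pf$ from above. It implies that $f$ is $(1+\eta)\omega$-psh near any contact point in $U$, for every $\eta>0$. Demailly's inequality $(dd^c\max(v,w))^n\ge\mathbf 1_{\{v\ge w\}}(dd^cv)^n$ then gives $\omega_{Pf}^n\le((1+\eta)\omega+dd^cf)^n$ on the contact set, and we let $\eta\to0$.

\section{The sharp inequality for a fixed exponent}\label{sec:fixed}

In this section $\theta$ is a K\"ahler form on $X$. It will later be a multiple of $\omega$.

\subsection{Local Bergman kernels and gluing (preliminaries)}

Fix finitely many charts $z_\alpha$, and write $U_\alpha(r)=\{|z_\alpha|<r\}$. We arrange that $z_\alpha$ maps a neighborhood of $\overline{U_\alpha(4)}$ onto a Euclidean ball, that $\theta=dd^c\rho_\alpha$ on this neighborhood, and that the sets $U_\alpha(1)$ cover $X$.

\begin{lem}\label{lem:glue}
Let $\phi_\beta$ be bounded psh functions near $\overline{U_\beta(3)}$, and suppose that the functions $\phi_\beta-\rho_\beta$ differ by at most $a>0$ on the overlaps of the sets $U_\beta(3)$. Then for each $\alpha$ there is a bounded $(1+Ca)\theta$-psh function $W$ on $X$ with
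\[
W=\phi_\alpha-\rho_\alpha+a(5-|z_\alpha|^2)\quad\text{on }U_\alpha(2).
\]
Here $C$ depends only on $\theta$ and the charts.
\end{lem}

\begin{proof}
Set $c_\alpha=5$ and $c_\beta=0$ for $\beta\ne\alpha$. Let $W(x)$ be the maximum of $\phi_\beta-\rho_\beta+a(c_\beta-|z_\beta|^2)$ over the $\beta$ with $x\in U_\beta(3)$. Where $|z_\beta|^2>7$, the term of index $\beta$ is at most $\phi_\beta-\rho_\beta-2a$, and so is dominated by the term of any index $\beta'$ with $|z_{\beta'}|<1$. Hence $W$ is locally the maximum of a fixed finite family of $(1+Ca)\theta$-psh functions. On $U_\alpha(2)$ the term of index $\alpha$ is at least $\phi_\alpha-\rho_\alpha+a$, and so dominates the others.
\end{proof}

Let $d\lambda$ be Lebesgue measure on $\C^n$ and $\B(r)=\{|z|<r\}$. For a ball $D$ and a bounded weight $\phi$, let $K_{D,\phi}(x,y)$ be the reproducing kernel of the holomorphic functions in $L^2(D,e^{-\phi}d\lambda)$. Thus
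\[
K_{D,\phi}(x):=K_{D,\phi}(x,x)=\sup_{0\ne f\in\mathcal O(D)}\frac{|f(x)|^2}{\int_D|f|^2e^{-\phi}d\lambda}.
\]
We use the following case of Berndtsson's theorem \cite{Bn1}: if $\phi_{\operatorname{Re}\xi}(z)$ is psh on $D\times\{0<\operatorname{Re}\xi<1\}$, then $s\mapsto\log K_{D,\phi_s}(x)$ is convex for each $x\in D$. We also need the usual localization property.

\begin{lem}\label{lem:local}
Let $\phi$ be bounded and psh on $\B(4)$, and let $D\subset\B(4)$ be a ball with center $x$ and radius $r$. Then $K_{D,\phi}(x)\le C_{n,r}K_{\B(4),\phi}(x)$.
\end{lem}

\begin{proof}
Take $f\in\mathcal O(D)$ and a cut-off function $\kappa\in C_c^\infty(D)$ equal to $1$ for $|z-x|\le r/2$. H\"ormander's estimate with the weight $\phi+n\log|z-x|^2+|z|^2$ gives a solution of $\bar\partial g=f\bar\partial\kappa$ on $\B(4)$ with
\[
\int_{\B(4)}|g|^2|z-x|^{-2n}e^{-\phi}d\lambda\le C_{n,r}\int_D|f|^2e^{-\phi}d\lambda .
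\]
This forces $g(x)=0$. So $\kappa f-g$ is holomorphic on $\B(4)$, takes the value $f(x)$ at $x$, and has norm at most a constant times that of $f$.
\end{proof}

\subsection{The mass of a local Bergman measure}

\begin{prop}\label{prop:cover}
Let $\phi$ be a bounded weight on $\B(4)$ and $K=K_{\B(4),\phi}$. Then
\[
\int_{\B(1)}Ke^{-\phi}d\lambda\le\frac2{\sin^{2n}(\pi/8)}\int_{\B(2)}\big(dd^c(\log K+|z|^2)\big)^n .
\]
\end{prop}

\begin{proof}
The product $\hat K(y,x)=K(y,x)e^{y\cdot\bar x}$ is a positive definite kernel, and hence the reproducing kernel of a Hilbert space of holomorphic functions. Let $d(x,y)\in[0,\pi/2]$ be the angle between the complex lines spanned by $\hat K(\cdot,x)$ and $\hat K(\cdot,y)$. It satisfies the triangle inequality, and
\begin{equation}\label{eq:angle}
\cos^2d(x,y)=\frac{|K(x,y)|^2}{K(x)K(y)}\,e^{-|x-y|^2}.
\end{equation}
Fix $x\in\B(1)$ and put $N(x,r)=\{y:d(x,y)<r\}$. On $N(x,\pi/4)$ we have $|x-y|^2<\log2$, so this set is relatively compact in $\B(2)$. We also have $K(y)\le2|K(x,y)|^2/K(x)$ there, and the reproducing property gives
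\begin{equation}\label{eq:two}
\int_{N(x,\pi/4)}Ke^{-\phi}d\lambda\le2 .
\end{equation}

Next we bound from below the volume of these sets for the form $\Omega=dd^c(\log K+|z|^2)$, by the argument behind Lelong's inequality. Choose an orthonormal basis $e_0,e_1,\dots$ of the Hilbert space with $e_0$ proportional to $\hat K(\cdot,x)$. On $N(x,\pi/4)$,
\[
h(y):=\tan^2d(x,y)=\sum_{j\ge1}|e_j(y)/e_0(y)|^2,\qquad\Omega=dd^c\log(1+h).
\]
The function $h$ is smooth and vanishes at $x$, and $h\ge|y-x|^2$ by \eqref{eq:angle}. Thus $\log h$ is psh and equals $\log|y-x|^2+O(1)$ near $x$, so $(dd^c\log h)^n$ has a unit mass at $x$. For a regular value $t<1$ of $h$, Stokes' theorem gives
\[
\int_{\{h<t\}}\Omega^n=\int_{\{h=t\}}\frac{d^ch\wedge(dd^ch)^{n-1}}{(1+t)^n}
=\Big(\frac t{1+t}\Big)^n\int_{\{h<t\}}(dd^c\log h)^n\ge\Big(\frac t{1+t}\Big)^n .
\]
Letting $t$ increase to $\tan^2(\pi/8)$, we get $\int_{N(x,\pi/8)}\Omega^n\ge\sin^{2n}(\pi/8)$.

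Suppose that $x_1,\dots,x_M\in\B(1)$ have mutual distances $d(x_i,x_j)\ge\pi/4$. The sets $N(x_i,\pi/8)$ are then disjoint, so $M\sin^{2n}(\pi/8)\le\int_{\B(2)}\Omega^n$. For a maximal such family the sets $N(x_i,\pi/4)$ cover $\B(1)$. Summing \eqref{eq:two} finishes the proof.
\end{proof}

For a bounded $\theta$-psh function $u$, let $K^u_\alpha$ be the Bergman kernel on the diagonal of $U_\alpha(4)$, in the coordinates $z_\alpha$, with weight $\rho_\alpha+u$.

\begin{prop}\label{prop:trace}
There is a constant $C$, independent of $u$, such that
\[
\int_{U_\alpha(1)}K^u_\alpha e^{-\rho_\alpha-u}d\lambda\le C .
\]
\end{prop}

\begin{proof}
Choose $r>0$ so that, for each $x\in U_\alpha(3)\cap U_\beta(3)$, the $z_\alpha$-ball $D$ of radius $r$ about $x$ lies in $U_\alpha(4)\cap U_\beta(4)$. The measures defining $K^u_\alpha$ and $K^u_\beta$ are comparable on $D$, uniformly in $u$. By restriction to $D$ and Lemma \ref{lem:local},
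\[
K^u_\beta(x)\le CK_{D,\rho_\alpha+u}(x)\le C'K^u_\alpha(x).
\]
So Lemma \ref{lem:glue} applies to $\phi_\beta=\log K^u_\beta$ with $a$ independent of $u$. For a uniform constant $C$, the resulting function $W$ is $C\theta$-psh on $X$ and satisfies
\[
0\le dd^c(\log K^u_\alpha+|z_\alpha|^2)\le C\theta+dd^cW\quad\text{on }U_\alpha(2).
\]
Since $\int_X(C\theta+dd^cW)^n=C^n\int_X\theta^n$, the claim follows from Proposition \ref{prop:cover}.
\end{proof}

\subsection{A sharp lower bound for the Bergman kernel}

The next proposition adapts the argument of \cite[Section 3.3]{BB} from the ball to $X$.

\begin{prop}\label{prop:lower}
Assume that $\eps(\theta)>n+1$. Then for every bounded $\theta$-psh function $u\le0$,
\[
\log K^u_\alpha\ge\frac{E_\theta(u)}{(n+1)^n}-C\quad\text{on }U_\alpha(1).
\]
\end{prop}

\begin{proof}
By compactness it is enough to prove the estimate uniformly near a given point $x_0\in\overline{U_\alpha(1)}$. Write $z=z_\alpha-z_\alpha(x_0)$ and $\rho=\rho_\alpha$.

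\emph{The reference potentials.} Since $\eps(\theta,x_0)>n+1$, there are $t>n+1$, $\eta>0$ and a $(1-\eta)\theta$-psh function $G$, smooth off $x_0$, with $G=t\log|z|^2+O(1)$. Let $\kappa$ be a cut-off function with support in $\{|z|<1\}$, equal to $1$ for $|z|\le1/2$. For small $a\in\C^n$ put $G_a(z)=G(z-\kappa(z)a)$, and $G_a=G$ off the unit ball. On $\{|z|<1/2\}$ this is a small translate of $G$, and off $\{|z|<1/4\}$ it is $C^2$-close to $G$. Hence there is $r_1\in(0,1/8)$ such that $G_a$ is $\theta$-psh for $|a|\le r_1$.

For such $a$ and $0<\delta\le1$ define
\[
\psi=\max\big\{G_a,\ (n+1)\log(|z-a|^2+\delta^2)-\rho-c\big\}\quad\text{on }\{|z|\le1\},
\]
and $\psi=G$ elsewhere. The constant $c$ is chosen, independently of $a$ and $\delta$, so that the first entry is the larger one near $|z|=1$. Then $\psi$ is bounded and $\theta$-psh. Because $t>n+1$, there is $r\in(0,1/4)$, also independent of $a$ and $\delta$, such that the second entry is the larger one on $D=\{|z-a|<r\}$. With constants independent of $a$ and $\delta$ from now on, we have
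\begin{equation}\label{eq:psi}
\psi\le C\ \text{ on }X,\qquad\psi\ge-C\ \text{ on }X\setminus D .
\end{equation}

Recall that
\begin{equation}\label{eq:FS}
\big(dd^c\log(|z|^2+\delta^2)\big)^n=\frac{n!}{\pi^n}\,\frac{\delta^2\,d\lambda}{(|z|^2+\delta^2)^{n+1}}
\end{equation}
is a probability measure on $\C^n$. It follows that on $D$
\[
\theta_\psi^n=m\,\nu,\qquad\nu:=\frac{e^{-\rho-\psi}d\lambda}{\int_De^{-\rho-\psi}d\lambda},\qquad m:=\frac{(n+1)^n}{(1+\delta^2/r^2)^n}.
\]
The weight $\rho+\psi$ is radial about $a$ on $D$, so constants are extremal for the Bergman kernel at $a$. Thus
\begin{equation}\label{eq:K0}
\log K_{D,\rho+\psi}(a)=-\log\int_De^{-\rho-\psi}d\lambda\ge\log\delta^2-C .
\end{equation}
The integral of $\log(1+|z|^2/\delta^2)$ against \eqref{eq:FS} is finite and independent of $\delta$. Together with $\psi\le C$, this gives
\begin{equation}\label{eq:E0}
E_\theta(\psi)\le\frac1{n+1}\int_D\psi\,\theta_\psi^n+C\le m\log\delta^2+C .
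\end{equation}

\emph{The convexity argument.} Let $u_s$ be the geodesic on $X$ from $u_0=\psi$ to $u_1=u$. The function $f(s)=\log K_{D,\rho+u_s}(a)$ is continuous on $[0,1]$, and it is convex by Berndtsson's theorem. Testing with a constant function, we find as $s\to0$
\[
s\,(f(1)-f(0))\ge f(s)-f(0)\ge-\log\int_De^{-(u_s-\psi)}\nu=\int_D(u_s-\psi)\,\nu+o(s).
\]
Off $D$ we have $u_s-\psi\le s(u-\psi)\le Cs$, by \eqref{eq:psi} and $u\le0$. Since the energy is affine along the geodesic, \eqref{eq:basic} gives
\[
s\,(E_\theta(u)-E_\theta(\psi))\le\int_X(u_s-\psi)\,\theta_\psi^n\le m\int_D(u_s-\psi)\,\nu+Cs .
\]
Combine the two displays, divide by $s$ and let $s\to0$. By \eqref{eq:K0} and \eqref{eq:E0} the terms $\log\delta^2$ cancel, and
\[
\log K_{D,\rho+u}(a)\ge f(0)+\frac{E_\theta(u)-E_\theta(\psi)-C}m\ge\frac{E_\theta(u)-C}m-C .
\]
Now let $\delta\to0$, so that $m\to(n+1)^n$, and apply Lemma \ref{lem:local}.
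\end{proof}

Inserting Proposition \ref{prop:lower} into Proposition \ref{prop:trace} and summing over the charts, we obtain the following.

\begin{thm}\label{thm:fixed}
If $\eps(\theta)>n+1$, then every bounded $\theta$-psh function $u\le0$ satisfies
\[
\log\int_Xe^{-u}dV\le\frac{-E_\theta(u)}{(n+1)^n}+C .
\]
\end{thm}

\section{The energy of envelopes and uniformity in the exponent}

For a continuous function $f$ on $X$ put
\[
Q(f)=\int_Xf\,\omega^n-E(Pf).
\]
This functional is continuous in the uniform norm and is unchanged when a constant is added to $f$. It equals $J(f)$ when $f$ is $\omega$-psh.

\subsection{Levi form integrals}

Fix a smooth $\omega$-psh function $u$. At a point where $du\ne0$, let $\kappa_1,\dots,\kappa_{n-1}\ge-1$ be the eigenvalues of $dd^cu$ on $\ker\partial u$ with respect to $\omega$. For a regular value $s$ of $u$ and $p,q\ge0$ set
\begin{gather*}
\ell(q,s)=n\int_{\{u=s\}}\prod_{i=1}^{n-1}(1+q\kappa_i)_+\ d^cu\wedge\omega^{n-1},\\
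\mu(s)=\int_0^1\ell(q,s)\,dq,\qquad H(p,s)=\int_0^p(p-q)\,\ell(q,s)\,dq .
\end{gather*}
The level set is oriented as the boundary of $\{u<s\}$. These functions are nonnegative and jointly continuous where defined. By Sard's theorem the regular values form an open set of full measure.

For $q\le1$ no factor is truncated, so by Stokes' theorem
\[
\ell(q,s)=n\int_{\{u=s\}}d^cu\wedge\omega_{qu}^{n-1}=\frac d{dq}\int_{\{u<s\}}\omega_{qu}^n .
\]
Hence $\mu(s)=\int_{\{u<s\}}(\omega_u^n-\omega^n)$ and $H(1,s)=\int_0^1dq\int_{\{u<s\}}(\omega_{qu}^n-\omega^n)$. Integrating in $s$ and using $E(u)=\int_0^1dq\int_Xu\,\omega_{qu}^n$, we get
\begin{equation}\label{eq:IJ}
\int_\R\mu(s)\,ds=I(u),\qquad\int_\R H(1,s)\,ds=J(u).
\end{equation}
Since $1+q\kappa_i\ge1-q$, we also have
\begin{equation}\label{eq:mu}
\int_{\{u=s\}}d^cu\wedge\omega^{n-1}\le\mu(s)\le V .
\end{equation}

\begin{lem}\label{lem:H}
Put $p_0=(n+1)^{1/n}$. Then
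\[
H(p,s)\le p^{n+1}H(1,s)\quad(p\ge1),\qquad H(p,s)\le\frac{\max(p,p_0)^{n+1}}{n+1}\,\mu(s)\quad(p\ge0).
\]
\end{lem}

\begin{proof}
Each function $(1/q+\kappa_i)_+$ is nonincreasing in $q$, and hence so is $\ell(q,s)/q^{n-1}$. For $p\ge1$ this gives
\[
H(p,s)=p^2\int_0^1(1-q)\,\ell(pq,s)\,dq\le p^{n+1}H(1,s).
\]
For the second inequality we may assume $p\ge p_0$, as $H$ increases with $p$. Then $p^{n+1}/(n+1)\ge p$, so the function
\[
b(q)=\frac{p^{n+1}}{n+1}\mathbf 1_{\{q<1\}}-(p-q)
\]
is nonnegative on $(0,1)$ and nonpositive on $(1,p)$. Direct integration shows that $\int_0^pb(q)q^{n-1}dq=0$. The monotonicity of $\ell/q^{n-1}$ now gives
\[
\frac{p^{n+1}}{n+1}\mu(s)-H(p,s)=\int_0^pb(q)\,\ell(q,s)\,dq\ge\ell(1,s)\int_0^pb(q)q^{n-1}dq=0 .\qedhere
\]
\end{proof}

\begin{prop}\label{prop:envelope}
For every nondecreasing $\chi\in C^1(\R)$,
\[
Q(\chi\circ u)\le\int_\R H(\chi'(s),s)\,ds .
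\]
\end{prop}

\begin{proof}
We build $\chi\circ u$ from the top down, one thin layer at a time. In this proof $C$ may depend on $u$ and $\chi$.

\emph{One layer.} Let $a<b$ be regular values of $u$ in $[\min u-1,\max u+1]$, and put $h=b-a$ and $p=\chi'(a)$. Let $\eta_{a,b}$ be the continuous function equal to $-h$ on $(-\infty,a]$, to $s-b$ on $[a,b]$, and to $0$ on $[b,\infty)$. We claim that if $f\in C^0(X)$ is constant on $\{u<b\}$, then
\begin{equation}\label{eq:layer}
Q(f+p\,\eta_{a,b}(u))-Q(f)\le h\,H(p,a)+Ch\int_{\{a\le u<b\}}\omega^n .
\end{equation}

Take $0<\delta<h$ so small that $[a,a+\delta]$ consists of regular values. Let $\eta$ be smooth and convex on $(-\infty,b)$, constant on $(-\infty,a]$, and equal to $\eta_{a,b}$ on $[a+\delta,\infty)$. Then $-h\le\eta\le0$ and $0\le\eta'\le1$, and $\eta\to\eta_{a,b}$ uniformly as $\delta\to0$. Put $f_q=f+q\eta(u)$ for $0\le q\le p$. By \eqref{eq:diff},
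\[
\frac d{dq}Q(f_q)=\int_{\{u<b\}}(-\eta(u))\,(\omega_{Pf_q}^n-\omega^n).
\]
The function $f_q$ is smooth on the open set $\{u<b\}$, so \eqref{eq:contact} applies there. On $\{u<a\}$ it is constant, so $\omega_{Pf_q}^n\le\omega^n$ and this region contributes at most zero. At a contact point in $\{a\le u<b\}$ the form
\[
\omega+dd^cf_q=\omega+q\eta'(u)\,dd^cu+q\eta''(u)\,du\wedge d^cu
\]
is semipositive. If $\eta''(u)\neq0$ at this point, then $du\ne0$, and restriction to $\ker\partial u$ shows that $1+q\eta'(u)\kappa_i\ge0$ for all $i$. Hence at all such contact points
\[
(\omega+dd^cf_q)^n=(\omega+q\eta'(u)\,dd^cu)^n+nq\,\eta''(u)\prod_i(1+q\eta'(u)\kappa_i)_+\,du\wedge d^cu\wedge\omega^{n-1}.
\]
On the whole layer the first term is at most $C\omega^n$ and the second is nonnegative. We may therefore integrate these bounds over the whole layer, which gives
\[
\frac d{dq}Q(f_q)\le Ch\int_{\{a\le u<b\}}\omega^n+h\int_a^{a+\delta}q\eta''(s)\,\ell(q\eta'(s),s)\,ds .
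\]
By the continuity of $\ell$ and the substitution $r=q\eta'(s)$, the last integral tends to $\int_0^q\ell(r,a)\,dr$ as $\delta\to0$, uniformly for $q\le p$. Integration over $0\le q\le p$ proves \eqref{eq:layer}.

\emph{Summation.} Choose regular values $s_0<\dots<s_N$ in $[\min u-1,\max u+1]$ with $s_0<\min u$ and $s_N>\max u$, and let $\Delta$ be the largest gap between them. Put
\[
F_j=\chi(s_N)+\sum_{i=j}^{N-1}\chi'(s_i)\,\eta_{s_i,s_{i+1}}(u).
\]
Then $Q(F_N)=0$, and $F_{j+1}$ is constant on $\{u<s_{j+1}\}$. Adding the inequalities \eqref{eq:layer} gives
\[
Q(F_0)\le\sum_{j=0}^{N-1}(s_{j+1}-s_j)\,H(\chi'(s_j),s_j)+CV\Delta .
\]
As $\Delta\to0$, $F_0$ tends uniformly to $\chi\circ u$. The sum is the integral of a step function. These step functions are uniformly bounded, by Lemma \ref{lem:H} and \eqref{eq:mu}, and converge to $H(\chi'(s),s)$ at every regular value $s$. Dominated convergence finishes the proof.
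\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $f$ be continuous with $\int_Xf\,\omega^n\le0$. Since $Pf\le f$, we have $Pf\le C$ by \eqref{eq:basic}. Theorem \ref{thm:fixed}, applied to $\theta=k_0\omega$ and the function $k_0(Pf-C)$, gives
\begin{equation}\label{eq:anyf}
\log\int_Xe^{-k_0f}dV\le\log\int_Xe^{-k_0Pf}dV\le\frac{k_0^{n+1}}{(n+1)^n}\Big(Q(f)-\int_Xf\,\omega^n\Big)+B,
\end{equation}
with $B$ independent of $f$.

Now let $u$ be smooth and $\omega$-psh with $\int_Xu\,\omega^n\le0$, and take $f=pu$ with $p=k/k_0\ge1$. Proposition \ref{prop:envelope}, Lemma \ref{lem:H} and \eqref{eq:IJ} give $Q(pu)\le p^{n+1}J(u)$. Hence
\[
Q(pu)-p\int_Xu\,\omega^n\le p^{n+1}\Big(J(u)-\int_Xu\,\omega^n\Big)=-p^{n+1}E(u),
\]
and \eqref{eq:mainE} follows from \eqref{eq:anyf}. If $p\ge p_0$, the second inequality of Lemma \ref{lem:H} gives $Q(pu)\le p^{n+1}I(u)/(n+1)$. For $u$ of mean zero this proves \eqref{eq:mainI}. \qed

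\section{The exponential inequality at the critical coefficient}

We now prove \eqref{eq:moser}. Its sharpness is shown in Section \ref{sec:test}. The case $n=1$ is contained in \eqref{eq:fontana}, so assume $n\ge2$. Let $u\ne0$ be smooth and $\omega$-psh with mean zero. Write $I=I(u)$, and let $|S|$ be the measure of a set $S$ for the probability measure $dV$.

\subsection{Two inequalities for functions of $u$}

Let $\chi$ be nondecreasing and Lipschitz. We claim that
\begin{equation}\label{eq:master}
\log\int_Xe^{-\chi(u)}dV\le-\int_X\chi(u)\,dV+\int_\R\Big(\frac{\chi'(s)}{n+1}\Big)^{n+1}\mu(s)\,ds+C(1+I),
\end{equation}
where $C$ depends on neither $u$ nor $\chi$. As $\mu$ is bounded and has compact support, we may assume after mollification that $\chi$ is $C^1$. Fix $k_0>(n+1)/\eps(\omega)$ and let $k_0f=\chi(u)-\int_X\chi(u)\,dV$. By Proposition \ref{prop:envelope} and Lemma \ref{lem:H},
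\[
Q(f)\le\frac1{n+1}\int_\R\big((\chi'/k_0)^{n+1}+p_0^{n+1}\big)\mu\,ds,
\]
and \eqref{eq:master} follows from \eqref{eq:anyf} and \eqref{eq:IJ}.

The Poincar\'e inequality, the coarea formula and \eqref{eq:mu} bound the variance of $\chi(u)$ by $C\int\chi'^2\mu\,ds$. Consequently
\begin{equation}\label{eq:poincare}
\Big(\int_X|\chi(u)|\,dV\Big)^2\le C\int_\R\chi'(s)^2\mu(s)\,ds\qquad\text{if }\ |\{\chi(u)=0\}|\ge\tfrac12 .
\end{equation}

\subsection{Volumes of sublevel sets}

Let $m$ be a median of $u$, so that $\{u\le m\}$ and $\{u\ge m\}$ both have measure at least $1/2$. Fix $0<\eta<1$ and define
\[
y(t)=\int_0^t(\mu(m-s)+\eta)^{-1/n}ds,\qquad Z=y\big((m-u)_+\big).
\]
The function $y$ is a bi-Lipschitz bijection of $[0,\infty)$.

\begin{lem}\label{lem:tail}
There is a constant $C$, independent of $u$ and $\eta$, such that $|\{Z\ge R\}|\le e^{C(1+I)}e^{-nR}$ for all $R\ge0$.
\end{lem}

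\begin{proof}
Take $\chi(s)=-(n+1)\min\{y((m-s)_+),R\}$. The definition of $y$ and the bound $\mu\le V$ give
\[
\int_\R\Big(\frac{\chi'}{n+1}\Big)^{n+1}\mu\,ds\le R,\qquad\int_\R\Big(\frac{\chi'}{n+1}\Big)^2\mu\,ds\le(V+1)^{1-1/n}R .
\]
Put $b(R)=\int_X\min(Z,R)\,dV$. Since $e^{-\chi(u)}=e^{(n+1)R}$ on $\{Z\ge R\}$, inequality \eqref{eq:master} yields
\begin{equation}\label{eq:boot}
|\{Z\ge R\}|\le\exp\big(-nR+(n+1)b(R)+C(1+I)\big).
\end{equation}
By \eqref{eq:poincare}, $b(R)\le C\sqrt R$. Hence $|\{Z\ge R\}|\le\min\{1,e^{C(1+I)-R/2}\}$, and integration in $R$ gives $\int_XZ\,dV\le C(1+I)$. So $b(R)\le C(1+I)$ for all $R$, and we insert this into \eqref{eq:boot}.
\end{proof}

\subsection{Proof of the inequality in Theorem \ref{thm:moser}}

We use Moser's lemma \cite{Mo} in the following rescaled form. If $g$ is nondecreasing and absolutely continuous on $[0,\infty)$, with $g(0)=0$ and $\int_0^\infty g'^{\,n+1}\le S$, then
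\begin{equation}\label{eq:moserlemma}
\int_0^\infty\exp\big(nS^{-1/n}g(r)^{(n+1)/n}-nr\big)\,dr\le C_n .
\end{equation}

\emph{The negative part of $u$.} At the critical coefficient the difference between the mean and the median cannot be ignored. We control it by the energy above the median, $I_+=\int_m^\infty\mu\,ds$. Let $m_-=\max(-m,0)$. Since $u$ has mean zero, $m_-\le\int_X(u-m)_+dV$, so $m_-^2\le CI_+$ by \eqref{eq:poincare}. Also $m_-/2\le\int_Xu_-\,dV=\int_Xu_+\,dV\le C$ by \eqref{eq:basic}. Hence there is a uniform constant $R_0>0$ with
\[
m_-^{n+1}\le R_0^n\,I_+ .
\]
Put $T=m-\min u$ and define
\[
g(r)=\frac{m_-}{R_0}\,r\quad(0\le r\le R_0),\qquad g(R_0+R)=m_-+\min\{y^{-1}(R),T\}\quad(R\ge0).
\]
Then $u_-\le m_-+(m-u)_+=g(R_0+Z)$. The substitution $R=y(t)$ gives
\[
\int_0^\infty g'^{\,n+1}=\frac{m_-^{n+1}}{R_0^n}+\int_0^T(\mu(m-t)+\eta)\,dt\le I+\eta T=:S .
\]
For any continuous nondecreasing $\Psi\ge0$, Lemma \ref{lem:tail} and the layer cake formula give
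\[
\int_X\Psi(Z)\,dV\le e^{C(1+I)}\int_0^\infty\Psi(R)\,ne^{-nR}dR .
\]
Take $\Psi(R)=\exp(nS^{-1/n}g(R_0+R)^{(n+1)/n})$. By \eqref{eq:moserlemma},
\[
\int_X\exp\big(nS^{-1/n}u_-^{(n+1)/n}\big)dV\le e^{C(1+I)}\,ne^{nR_0}C_n .
\]
Letting $\eta\to0$ replaces $S$ by $I$.

\emph{The positive part of $u$.} It suffices to show that $\sup_Xu\le CI^{1/(n+1)}$. For $I\ge1$ this follows from \eqref{eq:basic}. For $I<1$ we use the Sobolev inequality, which by \eqref{eq:IJ} and \eqref{eq:mu} gives $\|u\|_{L^{2n/(n-1)}}\le CI^{1/2}$. The sub-mean value inequality on coordinate balls of radius $r\le1$ and H\"older's inequality then yield
\[
\sup_Xu\le Cr^{1-n}I^{1/2}+Cr^2 .
\]
Choosing $r^2=I^{1/(n+1)}$ completes the proof. \qed

\begin{rem}\label{rem:growth}
On $\PP^n$ with the Fubini-Study form of volume one, let $u$ be the function $\max\{\log(|x_0|^2/|x|^2),-T\}$ minus its mean, where $x=[x_0:\dots:x_n]$ and $T$ is large. Then $I(u)\le T$, and $-u\ge T-C$ on a set of volume at least $e^{-T}/C$. The left side of \eqref{eq:moser} is therefore at least $e^{(n-1)T}/C$. So for $n\ge2$ the right side must in general grow exponentially in $I(u)$.
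\end{rem}

\section{The optimal constants and the Seshadri threshold}

\subsection{Test functions and sharpness}\label{sec:test}

Let $\theta$ be a K\"ahler form, with charts as in Section \ref{sec:fixed}. Fix $x\in X$, choose $\alpha$ with $x\in U_\alpha(1)$, and put $z=z_\alpha-z_\alpha(x)$. For $0<\delta\le1/2$ and $\gamma>0$ define
\[
L=-\log\delta^2,\qquad g_\delta=\min\{\log(|z|^2+\delta^2),0\},\qquad w_{\gamma,\delta}=P_\theta(\gamma g_\delta),
\]
where $g_\delta$ is extended by zero to $X$. Let $\sigma_\delta(\gamma)\in[0,1]$ be the measure of the set $\{w_{\gamma,\delta}=\gamma g_\delta<0\}$ for the probability measure \eqref{eq:FS}. Since $w_{\gamma,\delta}/\gamma=P_{\theta/\gamma}(g_\delta)$ is nonincreasing in $\gamma$, so is $\sigma_\delta(\gamma)$.

\begin{lem}\label{lem:test}
For $0<\Gamma\le n+1$ the following hold, with constants independent of $\Gamma$ and $\delta$.
\begin{enumerate}
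\item $-E_\theta(w_{\Gamma,\delta})\le L\int_0^\Gamma\gamma^n\sigma_\delta(\gamma)\,d\gamma+C\Gamma$.
\item $w_{\Gamma,\delta}\le-\Gamma(L-\log2)$ on a set of volume at least $e^{-nL}/C$. In particular $\log\int_Xe^{-w_{\Gamma,\delta}}dV\ge(\Gamma-n)L-C$.
\item If $\Gamma\le t<\eps(\theta,x)$, then $\int_Xw_{\Gamma,\delta}\,dV\ge-C_t\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:diff} and \eqref{eq:contact},
\[
-E_\theta(w_{\Gamma,\delta})\le\int_0^\Gamma d\gamma\int_{\{w_{\gamma,\delta}=\gamma g_\delta<0\}}(-g_\delta)(\theta+\gamma\,dd^cg_\delta)^n .
\]
On $\{g_\delta<0\}$ we have $(\theta+\gamma\,dd^cg_\delta)^n\le\gamma^n(dd^cg_\delta)^n+C|z|^{2-2n}d\lambda$. Using $-g_\delta\le L$ for the first term and $-g_\delta\le-\log|z|^2$ for the second gives (1). For (2), take the set $\{|z|<\delta\}$. For (3), let $G$ be $\theta$-psh with $G=t\log|z|^2+O(1)$ near $x$. Then $G/t-C\le g_\delta$ for all $\delta$, and hence $w_{\Gamma,\delta}\ge\Gamma(G/t-C)$.
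\end{proof}

\subsubsection*{Sharpness in Theorem \ref{thm:moser}}
Take $\theta=\omega$, let $\Gamma\to0$, and choose $\delta$ so that $\Gamma^{n+1}L=1/2$. Let $u$ be $w_{\Gamma,\delta}$ minus its mean. By (1),
\[
I(u)\le(n+1)J(w_{\Gamma,\delta})\le-(n+1)E(w_{\Gamma,\delta})\le\Gamma^{n+1}L+C\Gamma=\tfrac12+o(1).
\]
By (2) and (3), $-u\ge\Gamma(L-C)$ on a set of volume at least $e^{-nL}/C$. On that set $|u|^{(n+1)/n}I(u)^{-1/n}\ge(1-o(1))L$. With a coefficient $n'>n$, the integral in \eqref{eq:moser} is thus at least $e^{(n'-n-o(1))L}$, which tends to infinity. This completes the proof of Theorem \ref{thm:moser}.

\subsubsection*{The values of the constants in Theorem \ref{thm:optimal}}
Take $\theta=k\omega$. Then $A(k)$ is the infimum of the $A$ for which $\log\int_Xe^{-w}dV+AE_\theta(w)$ is bounded above on the nonpositive $w\in\mathcal E^1(X,\theta)$. For such an $A$, take $w=w_{n+1,\delta}$, divide by $L$, and use (1) and (2). This gives
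\begin{equation}\label{eq:liminf}
1\le A\,\liminf_{\delta\to0}\int_0^{n+1}\gamma^n\sigma_\delta(\gamma)\,d\gamma\le A\,(n+1)^n .
\end{equation}
Hence $A(k)\ge(n+1)^{-n}$ for all $k$. Theorem \ref{thm:main} gives equality when $k\eps(\omega)>n+1$. H\"older's inequality gives $A(k)\le(k'/k)^nA(k')$ for $k'>k$, so equality also holds when $k\eps(\omega)=n+1$.

Suppose that $k\eps(\omega)\ge n+1$ and fix $\Gamma<n+1$. By (3), the mean and the supremum of $w_{\Gamma,\delta}$ stay bounded as $\delta\to0$. Normalizing $w_{\Gamma,\delta}$ in either way therefore changes both sides of the inequality by $O(1)$. So if \eqref{eq:mainE} holds for normalized functions with a coefficient $Ak^{n+1}$, then $\Gamma-n\le A\Gamma^{n+1}/(n+1)$. Letting $\Gamma\to n+1$ gives $A\ge(n+1)^{-n}$. Finally, $I\le-(n+1)E$ on functions of mean zero, so a smaller coefficient in \eqref{eq:mainI} would give a smaller one in \eqref{eq:mainE}.

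\subsection{Necessity of the Seshadri condition (end of the proof of Theorem \ref{thm:optimal})}

It remains to show that $A(k)=(n+1)^{-n}$ implies $\eps(\theta,x)\ge n+1$, where $\theta=k\omega$ and $x$ is arbitrary. We use the following criterion.

\begin{lem}\label{lem:criterion}
Let $\theta'$ be a K\"ahler form with potential $\rho$ on $\{|z|<1\}$, and let $W$ be a bounded $\theta'$-psh function on $X$. Suppose that $t>0$, $0<r_1<r_2<1$ and
\[
\inf_{|z|=r_2}(W+\rho)-\sup_{|z|=r_1}(W+\rho)>t\log(r_2^2/r_1^2).
\]
Then $\eps(\theta',x)\ge t$.
\end{lem}

\begin{proof}
Approximate $W$ by a decreasing sequence of smooth $\theta'$-psh functions. The suprema over $\{|z|=r_1\}$ converge, so we may assume that $W$ is smooth. For a suitable constant $c$, the function $v=t\log|z|^2-\rho+c$ is larger than $W$ on $\{|z|=r_1\}$ and smaller on $\{|z|=r_2\}$. Take $v$ on the inner ball, a regularized maximum of $v$ and $W$ on the shell, and $W$ elsewhere.
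\end{proof}

Assume that $A(k)=(n+1)^{-n}$. Letting $A$ decrease to this value in \eqref{eq:liminf}, we find that $\int_0^{n+1}\gamma^n(1-\sigma_\delta(\gamma))\,d\gamma\to0$. By monotonicity,
\begin{equation}\label{eq:full}
\lim_{\delta\to0}\sigma_\delta(\gamma)=1\qquad\text{for every }\gamma<n+1 .
\end{equation}
So the envelope touches its obstacle at most points near $x$. Lemma \ref{lem:criterion} requires a lower bound on a whole sphere. To obtain one we use Kiselman's attenuation of singularities \cite{Ki2}, with suprema over balls compared between charts as in \cite{BK}.

Fix $0<t<\gamma<n+1$ and $c>0$, and put $F(R)=\gamma\log(1+R^2)$. Choose $\tau>0$ with $\gamma\tau<c\log2$, and then $R$ so large that
\begin{equation}\label{eq:gap}
F(2R+\tau)-F(R+\tau)>t\log4 .
\end{equation}
Let $\delta$ be small, $w=w_{\gamma,\delta}$ and $r=\tau\delta$. For $y$ near $\overline{U_\beta(3)}$, let $M_\beta(y,s)$ be the maximum of $\rho_\beta+w$ on the closed $z_\beta$-ball of radius $s$ about $y$, and put
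\[
\phi_\beta(y)=\inf_{0<s<r}\big(M_\beta(y,s)-c\log(s/r)\big).
\]
The function $M_\beta(y,|e^\xi|)$ is continuous and psh in $(y,\xi)$. Hence $M_\beta$ is convex in $\log s$, and $\phi_\beta$ is psh by Kiselman's minimum principle \cite{Ki1}. It is bounded, since $\rho_\beta+w\le\phi_\beta\le M_\beta(\cdot,r)$.

There is $\Lambda\ge1$, depending only on the charts, such that on the overlaps a small $z_\beta$-ball of radius $s/\Lambda$ lies in the concentric $z_{\beta'}$-ball of radius $s$. It follows that
\[
\phi_\beta-\rho_\beta\le\phi_{\beta'}-\rho_{\beta'}+c\log\Lambda+Cr .
\]
Once $r\le c$, Lemma \ref{lem:glue} applies with $a$ equal to a fixed multiple of $c$. It gives a bounded $(1+Cc)\theta$-psh function $W$, with $C$ depending only on $\theta$ and the charts. Near $x$ the difference $W-\phi_\alpha$ is a smooth function independent of $\delta$.

We now examine $\phi_\alpha$ in the variable $\zeta=z/\delta$. On any bounded set we have $w(\delta\zeta)+\gamma L\le F(|\zeta|)$ for small $\delta$. By \eqref{eq:full}, equality holds there outside a set whose Lebesgue measure tends to zero. Therefore, for each fixed $s>0$,
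\begin{equation}\label{eq:rescale}
M_\alpha(\delta\zeta,\delta s)-\rho_\alpha(x)+\gamma L\longrightarrow F(|\zeta|+s)\quad\text{uniformly for }|\zeta|\le2R .
\end{equation}
Since $F'\le\gamma$, this shows that $M_\alpha(\cdot,2r)-M_\alpha(\cdot,r)<c\log2$ on $\{|z|\le2R\delta\}$ for small $\delta$. By convexity, $M_\alpha(y,s)-c\log s$ is nonincreasing on $0<s\le r$ at these points, so $\phi_\alpha=M_\alpha(\cdot,r)$ there. Using \eqref{eq:rescale} again,
\[
\inf_{|z|=2R\delta}\phi_\alpha-\sup_{|z|=R\delta}\phi_\alpha\longrightarrow F(2R+\tau)-F(R+\tau).
\]
Adding a fixed smooth function to $\phi_\alpha$ changes the left side by $O(\delta)$. By \eqref{eq:gap}, Lemma \ref{lem:criterion} therefore applies to $W$ and $\theta'=(1+Cc)\theta$ for small $\delta$, and gives $(1+Cc)\,\eps(\theta,x)\ge t$. Letting $c\to0$ and $t\to n+1$ finishes the proof. \qed

\section{Applications to Fano manifolds and Monge-Amp\`ere equations}\label{sec:appl}

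\subsection{The Fano setting (proof of Corollary \ref{cor:fano})}

Angehrn and Siu \cite{AS} proved that $K_X+mL$ is base point free when $L$ is ample and $m\ge n(n+1)/2+1$. With $L=-K_X$, this shows that $-NK_X$ is base point free for $N=n(n+1)/2$. An ample and base point free line bundle has Seshadri constant at least one at every point \cite[Example 5.1.18]{La}. Hence $\eps(\omega)\ge1/N$, and Theorem \ref{thm:main} applies when $k_0>(n+1)N$. The statement for $k\le k_0$ follows from the case $k=k_0$ by H\"older's inequality. \qed

\subsection{Existence of extremals (proof of Corollary \ref{cor:ma})}

For $a>(n+1)^n$, an upper bound for $\mathcal G_a$ would lower the coefficient in \eqref{eq:mainE} for functions of mean zero, contrary to Theorem \ref{thm:optimal}.

For $a<(n+1)^n$ we insert the sharp constant into the variational argument of \cite{BBGZ} and \cite[Section 7.1]{BB}. The functional $\mathcal G_a$ is unchanged by adding constants, so normalize $\sup_Xu=0$. Since $A(k)<1/a$, there is $\delta>0$ with $\mathcal G_a\le\delta E+C$. The sets $\{\sup_Xu=0,\ E\ge-C\}$ are compact in $L^1$, and $E$ is upper semicontinuous. On these sets $e^{-ku}$ is bounded in $L^2$ by Theorem \ref{thm:main}, so $\int_Xe^{-ku}dV$ is continuous there. Hence $\mathcal G_a$ has a maximizer $u\in\mathcal E^1(X,\omega)$.

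We have $a<(n+1)^n\le k^n\eps(\omega)^n\le k^nV$. The functional
\[
\mathcal R(v)=\frac1k\log\int_Xe^{-kv}dV-\Big(\frac{k^n}a-\frac1V\Big)\int_Xv\,\omega^n
\]
is therefore decreasing in $v$, and $\mathcal G_a=\frac{k^n}aE+\mathcal R$. For $g\in C^0(X)$ the function
\[
t\mapsto\frac{k^n}aE(P(u+tg))+\mathcal R(u+tg)
\]
is at most $\mathcal G_a(P(u+tg))$, and so is maximal at $t=0$. Formula \eqref{eq:diff} remains valid at $q=0$ for $f=u\in\mathcal E^1(X,\omega)$ \cite{BBGZ}, and differentiation gives \eqref{eq:mf}. The right side of \eqref{eq:mf} has a density in $L^2$, so $u$ is bounded by Ko\l odziej's theorem \cite{Ko} and uniqueness in $\mathcal E^1(X,\omega)$. That density is a smooth positive function of $(u(x),x)$, and bounded solutions of such equations are smooth by the theorem of Sz\'ekelyhidi and Tosatti \cite{ST}. \qed

\end{document}
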